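\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\Lift}{\mathcal L}
\newcommand{\T}{\mathcal T}
\newcommand{\Hh}{\mathcal H}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Imag}{Im}

\begin{document}

\title[Lifting braids over aspherical surfaces]{Lifting braids over aspherical surfaces and\\ the isotopy problem for branched covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

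\begin{abstract}
Let $p\colon F\to S$ be a primitive simple branched cover of degree $d\geq 3$ with $n$ branch points, where $S$ is a closed surface, orientable or not, with $\chi(S)\leq 0$. The lift of a braid over $S$ preserves the homotopy class of $p$. We show that the converse holds, and that homotopic simple branched covers are isotopic, exactly when $n\not\equiv 2 \pmod{2\chi(S)}$. Only the $3$-fold covers of the torus and of the Klein bottle with four branch points are left undecided. Over every hyperbolic base there are exceptional covers with arbitrarily many branch points, and for these the lifts of braids have infinite index in the stabilizer of the homotopy class.
\end{abstract}

\maketitle

\section{Introduction}

Hilden \cite{Hi} and Berstein--Edmonds \cite{BE} proved that, under a simple branched cover of $S^2$ of degree at least three, all orientation-preserving mapping classes are lifts of braids. Bais, Morgan and Zuddas \cite{BMZ} recently obtained the analogue for non-orientable surfaces covering $\RP^2$ with degree at least five. Here we study the lifting problem over all the other closed surfaces.

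Let $p\colon F\to S$ be a simple branched cover of closed connected surfaces with $n$ branch points. We assume that $p$ is \textsl{primitive}, that is, surjective on fundamental groups; every simple cover is a primitive one followed by an unbranched cover. Let $\Lift_p\subset\B_n(S)$ be the group of liftable braids and $\lambda_p\colon\Lift_p\to\M(F)$ the lifting homomorphism. A braid is represented by a homeomorphism of $S$ isotopic to the identity, so the image of $\lambda_p$ lies in
\[\M_p(F)=\{[\varphi]\in\M(F)\mid p\circ\varphi\text{ is homotopic to }p\}.\]
The question is whether this is the only constraint. Call two covers $p,q\colon F\to S$ \textsl{isotopic} if $q=\psi\circ p\circ\varphi$ for homeomorphisms $\psi$ and $\varphi$ that are both isotopic to the identity. Then $[\varphi]\in\im\lambda_p$ if and only if $p\circ\varphi$ is isotopic to $p$. So we are asking whether homotopy implies isotopy for branched covers.

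The answer depends on a congruence. When $\chi(S)=0$, congruence modulo $2\chi(S)$ means equality.

\begin{thm}\label{thm:1}
Let $\chi(S)\leq0$ and let $p\colon F\to S$ be a primitive simple branched cover of degree $d\geq3$ with $n\not\equiv2\pmod{2\chi(S)}$ branch points. If $\chi(S)=0$, assume that $(d,n)\neq(3,4)$. Then every simple branched cover homotopic to $p$ is isotopic to $p$. In particular, $\im\lambda_p=\M_p(F)$.
\end{thm}

\begin{thm}\label{thm:2}
Let $\chi(S)\leq0$ and let $p\colon F\to S$ be a primitive simple branched cover of degree $d\geq3$ with $n\equiv2\pmod{2\chi(S)}$ branch points. Then there is a separating curve $c\subset F$ such that the Dehn twist $t_c$ lies in $\M_p(F)$ and no non-zero power of $t_c$ lies in $\im\lambda_p$. In particular, the homotopy class of $p$ contains infinitely many isotopy classes of simple branched covers.
\end{thm}

For example, for primitive $d$-fold covers of the genus two surface by the genus $g$ surface, with $d\geq3$, homotopy implies isotopy if and only if $g-d$ is odd. Thus the obstruction does not disappear as the number of branch points grows. We do not settle the case $(d,n)=(3,4)$ over the torus and the Klein bottle.

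Since $\Lift_p$ has finite index in the finitely generated group $\B_n(S)$, Theorem \ref{thm:1} has the following consequence.

\begin{cor}
Under the hypotheses of Theorem \ref{thm:1}, the stabilizer in $\M(F)$ of the conjugacy class of the epimorphism $p_*\colon\pi_1(F)\to\pi_1(S)$ is finitely generated. For each of its elements, $p$ extends to a fiber-preserving simple cover of $S\times S^1$ by the mapping torus, branched over a closed braid.
\end{cor}

\subsubsection*{Proof strategies}
For Theorem \ref{thm:1} we assign an isotopy class of branched covers to each generic map homotopic to $p$, and check that it stays constant along a generic homotopy. The class is obtained by cancelling negative sheets, removing certain circles from the preimage of a system of arcs, and absorbing handles at ramification points. The work is to show that the choices do not matter. This breaks down when $F$ is the connected sum of two unbranched covers of degrees $d+k$ and $-k$, or is an unbranched cover with one tube attached. These shapes occur exactly when $n=2-2k\chi(S)$ with $k\geq0$. To prove Theorem \ref{thm:2} over a hyperbolic base, we use the energy of harmonic maps on Teichm\"uller space. The shapes just described are its highest critical points at infinity, and this lets us move any proposed isotopy close to them, where it can be ruled out.

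\subsubsection*{Historical note}
Edmonds \cite{Ed} determined which homotopy classes contain a branched cover. Gabai and Kazez \cite{GK1,GK2} classified simple covers up to equivalence, which allows arbitrary homeomorphisms of $F$. The image of $\lambda_p$ on homology was found by Kazez \cite{Ka} for stable covers of orientable surfaces, and by Calsamiglia, Deroin and Francaviglia \cite{CDF} for primitive covers of the torus with $d\geq3$. Over the torus, Theorem \ref{thm:1} adds that the whole Torelli group consists of lifts of braids. The torus case of Theorem \ref{thm:2} is a genus two phenomenon that goes back to Mess \cite{Me}; see also \cite{CDF}. Our cancellation of sheets is a one-parameter version of the method of Kneser \cite{Kn} and Edmonds, and our surgeries of arcs are of the kind used in \cite{HV}. The use of energy on Teichm\"uller space goes back to \cite{SU,SY}; Deroin--Tholozan \cite{DT} and Lin \cite{Li} have recently used it to construct branched hyperbolic structures.

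\subsubsection*{Outline}
Section \ref{sec:covers} collects facts about branched covers, and Section \ref{sec:handles} shows how to absorb handles. Section \ref{sec:pictures} encodes maps by pictures. We remove circles in Section \ref{sec:circles} and cancel negative sheets in Section \ref{sec:negative}, which proves Theorem \ref{thm:1}. Theorem \ref{thm:2} is proved in Section \ref{sec:exceptional}.

\section{Branched covers}\label{sec:covers}

Throughout, $\chi(S)\leq0$, so $S$ is aspherical, and $d\geq3$. A $d$-fold branched cover is \textsl{simple} if each branch point has $d-1$ preimages; the critical one is a \textsl{ramification point}. The number $n=d\chi(S)-\chi(F)$ of branch points is even, and it is positive if the cover is primitive.

A branched cover $p$ identifies the orientation system of $F$ with the pull-back of that of $S$. We carry this identification along homotopies. Thus the regular points of a map homotopic to $p$ have signs, and a regular fiber has signed count $d$. A subsurface mapped into a disk is orientable, and a curve with null-homotopic image is two-sided.

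\begin{theorem}[Gabai--Kazez \cite{GK1,GK2}]\label{thm:GK}
If $p,q\colon F\to S$ are primitive simple branched covers of the same degree, then $q=\psi\circ p\circ\varphi$ for some homeomorphisms $\psi$ and $\varphi$.
\end{theorem}

\begin{lemma}\label{lem:disk}
Let $R$ be a connected surface and let $p,q\colon R\to\Delta$ be simple branched covers of a disk that agree on $\partial R$.
\begin{enumerate}[(a)]
\item We have $q=\psi\circ p\circ\varphi$ for homeomorphisms that fix the boundaries pointwise.
\item If $R$ is planar, or if the degree is three and $\partial R$ is connected, then $p$ and $q$ are isotopic relative to the boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) says that the braid group acts transitively on transitive tuples of transpositions with a given product; see \cite[Theorem A]{MP} and its proof. For (b) we need every mapping class of $R$, relative to $\partial R$, to be the lift of a braid. In degree three this is Hilden's theorem for surfaces with one boundary component \cite{BW,MM}.

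If $R$ is planar, regard $p$ as a rational function with one pole for each boundary component. A mapping class of $R$ is represented by a loop of configurations of the poles, each with a tangent direction. The rational functions with given poles of given orders, whose leading terms are positive along the given directions, form a convex set. Those with a multiple finite critical value have real codimension two in the total space. So the loop lifts to a loop of simple covers based at $p$.
\end{proof}

An \textsl{interval} is a simple arc in $S$ that meets the branch set exactly in its two endpoints. Suppose that a lift of an interval joins two ramification points. The other lift with the same initial point is its \textsl{twin}. If the twin has the same final point, the two lifts form a \textsl{vanishing cycle}, and the half twist about the interval lifts to the Dehn twist about this curve. Otherwise we call the lift a \textsl{triple arc}. A triple arc lies in a disk that covers a neighborhood of the interval with degree three.

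\begin{lemma}\label{lem:triple}
Let $q\colon Y\to S$ be a primitive simple cover of degree $d$ with $n$ branch points. Every ramification point is an endpoint of a triple arc. Unless $\chi(S)=0$ and $(d,n)=(3,2)$, every path between ramification points is homotopic, relative to its endpoints, to a concatenation of triple arcs.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:GK} it suffices to treat one cover for each $(d,n)$. Let $A\subset S$ be a non-separating annulus with boundary curves $\partial_\pm A$, written as the union of a disk $\Delta$ and a band. Over $\Delta$ take $d-3$ trivial sheets and a $3$-fold cover $R$ with monodromies $(1\,2),\dots,(1\,2),(2\,3)$ at branch points $b_1,\dots,b_n$. Let $x,y\in\partial\Delta$ be the ends of the core of the band. Their six preimages alternate along the circle $\partial R$. Join each preimage of $x$ to a preimage of $y$ by one of three bands $a_1,a_2,a_3$, as follows.
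\begin{enumerate}[(I)]
\item In general, join it to the opposite preimage. The bands $a_1$ and $a_2$ cover the band of $A$ once, while $a_3$ runs through all the trivial sheets.
\item If $(d,n)=(3,2)$ and $\chi(S)<0$, join it instead to the next preimage.
\end{enumerate}
We obtain a connected cover $W\to A$. In (I) both $\partial_\pm A$ have connected preimage. This cover extends over a torus or Klein bottle summand containing $A$, and then over $S$ with trivial monodromy on the other summand. In (II) one boundary curve, say $\partial_+A$, has connected preimage and the other has trivial monodromy. This cover extends over $S$ because a $3$-cycle is both a commutator and a square. The extension $q$ is primitive, since $W$ is connected and $\pi_1(W)\to\pi_1(A)$ is onto. Call a path \textsl{good} if it is homotopic to a concatenation of triple arcs.

\smallskip\noindent\textit{Paths in $R$.}
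Each interval in $\Delta$ from $b_n$ to $b_i$ that passes above the chain $b_1b_2\cdots b_n$ lifts to a triple arc. This proves the first assertion. For $i\leq n-2$ it also shows that one half of the vanishing cycle over $b_ib_{i+1}$ is good. The lifted half twist about $b_ib_{i+1}$ exchanges the two halves, so both are good. Since $R$ deformation retracts onto the preimage of the chain, all paths in $R$ between ramification points are good.

\smallskip\noindent\textit{The bands.}
Join two points of $\partial\Delta$ by disjoint arcs to two different branch points. Each of these arcs has one lift in $R$ that does not end at a ramification point; we say that its initial point is \textsl{omitted}. If $n=2$, the two omitted points are opposite on $\partial R$, and each of the three opposite pairs can occur. If $n\geq4$, any preimages of the two points can be the omitted ones. Both statements follow from Lemma \ref{lem:disk}(a), by listing the tuples of transpositions whose product is a given $3$-cycle.

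Close up the core of the band by such arcs to get an interval. In (I) with $d\geq4$, omit the ends of $a_2$. The lift through $a_1$ is then a triple arc, since its twin ends in a trivial sheet. In (I) with $d=3$ and $n\geq4$, omit the initial point of $a_2$ and the final point of $a_3$, with the same effect. So $a_1$, extended within $R$, is good, and so is $a_2$. In (II), omitting an opposite pair gives a triple arc through the one band that has no omitted end. So all three bands are good.

\smallskip\noindent\textit{The complement of $A$.}
Let $h$ be a simple arc in $S\setminus\Int A$ from a point of $\partial_+A\cap\Delta$ to a point of $\partial_-A\cap\Delta$, and let $\widetilde h$ be any lift. Twisting $h$ about $\partial_\pm A$ changes $\widetilde h$ by paths in $\partial W$. Close up $h$ as above, in such a way that the two non-omitted points over $\partial_+A$ are consecutive sheets of the cyclic cover of $\partial_+A$. We can arrange that $\widetilde h$ ends at a non-omitted point, in (I) by twisting about $\partial_-A$ and in (II) by the choice of the omitted pair. By twisting about $\partial_+A$, we can make $\widetilde h$ start at either non-omitted point. For one choice the twin runs along $h$ on the sheet after that of $\widetilde h$, and for the other on the sheet before. These sheets differ because $d\geq3$, so at least one choice gives a triple arc.

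Twisting $d$ more times gives another triple arc. Hence the preimage of $\partial_+A$, joined to a ramification point within $R$, is a good loop. It runs once over each $a_i$, so $a_3$ is good too. Thus all paths in $W$ between ramification points are good, and then so is each $\widetilde h$, extended within $W$. Arcs such as $h$ cut $S\setminus\Int A$ into disks, which completes the proof.
\end{proof}

\section{Absorbing handles}\label{sec:handles}

In this section $n=d\chi(S)-\chi(F)$, and we exclude the case $\chi(S)=0$, $(d,n)=(3,4)$.

A \textsl{handle} is an embedded one-holed torus $H\subset F$. Let $Y$ be obtained by collapsing $H$ to a point, and let $q\colon Y\to S$ be a primitive simple cover. To \textsl{absorb} $H$, push that point along a path to a ramification point of $q$. Then replace the local model $z\mapsto z^2$ by a double cover of a disk by $H$, with three branch points. The result is a simple cover $F\to S$. A family $\Hh$ of disjoint handles can be absorbed one at a time into a primitive simple cover $q$ of the surface $F/\Hh$ in which each of them is collapsed.

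\begin{proposition}\label{prop:absorb}
The isotopy class $q*\Hh$ of the resulting cover depends only on $\Hh$ and on the isotopy class of $q$.
\end{proposition}

\begin{proof}
Changing $q$ by an isotopy only changes the paths. Suppose that two absorptions of a handle differ by pushing it along a triple arc, with any choices of framing and of double cover. They agree outside a one-holed torus that covers a disk with degree three, so they are isotopic by Lemma \ref{lem:disk}(b). Together with Lemma \ref{lem:triple}, this proves the statement for one handle.

For several handles, induction shows that the result depends only on the first absorption. Absorptions of two different handles at two different ramification points can be carried out simultaneously, so they lead to the same result. If the two points coincide, first move one handle along a triple arc. Two absorptions of the same handle are compared through an absorption of another one.
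\end{proof}

\begin{definition}
A \textsl{coarse cover} is a map $f\colon F\to S$, homotopic to a primitive $d$-fold branched cover, together with a finite union $\Delta\subset S$ of disjoint disks such that $f$ is a $d$-fold covering over $S\setminus\Int\Delta$. Its \textsl{pieces} are the components of $f^{-1}(\Delta)$.
\end{definition}

Choose a family $\Hh$ consisting of $\gamma$ disjoint handles in each piece of genus $\gamma$. In $F/\Hh$ the pieces become planar. Replace $f$ on each of them by a simple branched cover with the same boundary values. This gives a primitive simple cover $q$ of $F/\Hh$, unique up to isotopy by Lemma \ref{lem:disk}(b). Set
\[I(f)=q*\Hh.\]

\begin{proposition}\label{prop:coarse}
The class $I(f)$ does not depend on $\Hh$, and it does not change when $\Delta$ is enlarged. If $f$ is a simple branched cover, then $I(f)$ is its isotopy class.
\end{proposition}

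\begin{proof}
Let $R$ be a piece of genus $\gamma\geq1$. The group $\M(R)$ of mapping classes relative to the boundary acts transitively on the choices of handles in $R$. So we must show that it fixes $q*\Hh$. Let $H\subset R$ be a subsurface of genus $\gamma$ with connected boundary that contains the chosen handles.

The standard generators of $\M(R)$ \cite[\S4.4]{FM} can be taken to be twists about curves in $H$, curves in $R\setminus H$, and curves $w$ of the following kind. The curve $w$ meets $H$ in a non-separating arc, and it meets $R\setminus H$ in an arc that divides the components of $\partial R$ into two non-empty sets. Curves $w$ giving the same division are equivalent under the twists of the first two kinds.

A homeomorphism supported in $R\setminus H$ preserves the handles and the isotopy class of $q$, so it fixes $q*\Hh$. For the other generators we absorb the handles of $R$ first. By Proposition \ref{prop:absorb}, it suffices to find one way of doing so whose result is fixed by the generator, up to isotopy. All these handles can be absorbed successively near one ramification point, so that $H$ becomes a double cover of a disk.

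For a twist in $H$, use an endpoint of a triple arc. Then $H$ lies in a $3$-fold cover of a disk with connected boundary, and Lemma \ref{lem:disk}(b) applies. For $w$, choose $q$ on the planar piece so that it has a vanishing cycle dividing $\partial R$ in the prescribed way, and use a ramification point on this cycle. We obtain a double cover of a disk with $2\gamma+2$ branch points. Its standard chain of vanishing cycles has $2\gamma$ curves in $H$, and its last curve is of the required kind. The twist about that curve is the lift of a half twist.

Now enlarge $\Delta$ to $\Delta'$. By Lemma \ref{lem:disk}(a), the cover $q$ is obtained by absorbing some handles $\Hh'$, contained in its pieces over $\Delta'$, into a cover $q'$ whose pieces over $\Delta'$ are planar. We may take $\Hh'$ disjoint from $\Hh$. Both definitions of $I(f)$ then give $q'*(\Hh\cup\Hh')$. For the last assertion, take small disks around the branch points.
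\end{proof}

\section{Pictures}\label{sec:pictures}

Fix a primitive simple cover $p\colon F\to S$. All maps $F\to S$ in this and the next two sections are homotopic to $p$. Choose a disk $D\subset S$, and disjoint arcs $\alpha_1,\dots,\alpha_r$ that cut $S^\circ=S\setminus\Int D$ into a disk $V$. Here $r=2-\chi(S)\geq2$. The disk $V$ has $2r$ \textsl{sides}, two for each $\alpha_i$, separated by arcs of $\partial D$ called \textsl{corners}. We number the sides cyclically by $\Z/2r$.

A map $f$ is \textsl{standard} if $f^{-1}(D)$ is a union of disjoint disks, each mapped homeomorphically. We call these disks \textsl{vertices}, and write $F^\circ$ for the complement of their interiors. There are $d+k$ positive and $k$ negative vertices for some $k\geq0$, the \textsl{level} of $f$. A \textsl{state} is a class of standard maps under homotopy through standard maps.

When $f$ is transverse to the $\alpha_i$, its \textsl{picture} $\Pi$ consists of the vertices and of the arcs and circles forming $f^{-1}(\bigcup\alpha_i)$. Each arc or circle has a \textsl{label} $i$, and each of its two sides has a \textsl{type} in $\Z/2r$. The \textsl{regions} are the components of $F^\circ$ cut along $\Pi$. They map to $V$, so they are orientable.

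A \textsl{bridge} is an arc $\delta$ in a region joining two sides of the same type. Surgery along $\delta$ gives a picture $\Pi_\delta$. A \textsl{move} is such a surgery, an isotopy, or the creation or deletion of a circle bounding an empty disk. By transversality, two pictures represent the same state if and only if they are related by moves; see \cite{Fe} for this calculus. Every move or its inverse is \textsl{non-increasing}, meaning that it does not increase the number of circles. The non-increasing surgeries are those whose bridge joins two different arcs or circles.

An arc is \textsl{positive} or \textsl{negative} if both its vertices are, and it is a \textsl{fold} otherwise. The two ends of a fold lie over the same endpoint of $\alpha_i$, while the ends of any other arc lie over different endpoints. Counting negative vertices shows that there are equally many folds over the two endpoints of $\alpha_i$.

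In a picture without folds, each boundary component of a region is either a side of a circle or a \textsl{polygon}. A polygon is positive or negative, and it covers $\partial V$ with some degree $j\geq1$, so it has $j$ sides of each type. A region is \textsl{thick} if it has a polygon. Its \textsl{degree} is the sum of the degrees of its polygons, and its positive and negative degrees are defined likewise. Since $\chi(F)=(d+2k)(1-r)+\sum\chi(R)$, we have
\begin{equation}\label{eq:count}
\sum_R\big(\deg R-\chi(R)\big)=n+2k\chi(S).
\end{equation}

We use three kinds of surgery repeatedly.
\begin{itemize}
\item[-] A \textsl{tether} is a bridge from a circle to an arc. Surgery along it removes the circle. In a picture without folds, every side of a circle in a thick region has a tether.
\item[-] Let $z$ be a curve in a region, joined by a path to a side of an arc $a$. Consider the bridge that follows the path, goes around $z$ and returns. Surgery replaces $a$ by its band sum with $z$ and creates a circle parallel to $z$. If we view $z$ as the waist of a tube, one foot of the tube has been \textsl{pushed across} $a$. A tether undoes this.
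\item[-] A \textsl{handle crossing} replaces an arc by its band sum with the boundary of a handle contained in an adjacent region. It is achieved by pushing one foot of the handle across the arc and then tethering the new circle from its other side.
\end{itemize}

\begin{lemma}\label{lem:bring}
In a picture without folds, suppose that a region $R$ of positive degree one is joined, by a path crossing only positive arcs, to a region of positive degree at least two. Then the positive degree of $R$ can be raised by surgeries between different positive arcs, along bridges lying in regions of positive degree at least two. The same holds with the signs reversed.
\end{lemma}

\begin{proof}
Take a shortest such path. Let $a$ be the last arc it crosses and $R'$ its last region. Another positive arc has a side in $R'$ of the same type as the side of $a$. Surger along a bridge between these two sides. The opposite sides of the two new arcs lie in one region, which contains the penultimate region of the path. So this region has positive degree at least two, and the path has become shorter.
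\end{proof}

\section{Removing circles}\label{sec:circles}

In this section all pictures have level zero, and the hypotheses of Theorem \ref{thm:1} hold. In particular, $n\neq2$.

A picture $\Pi$ without circles is the picture of a coarse cover with a single disk, lying in $V$. This defines $I(\Pi)$. Consider a surgery between two different arcs. There is a coarse cover with one additional branch point, lying on $\alpha_i$, such that the two pictures arise by moving this point to one side of $\alpha_i$ or the other. By Proposition \ref{prop:coarse}, they have the same value of $I$. A handle crossing also preserves $I$: if we include the handle in $\Hh$, it changes $q$ only by an isotopy.

\begin{proposition}\label{prop:level0}
The function $I$ extends to all pictures of level zero and is invariant under moves.
\end{proposition}

We argue by induction. Fix $m\geq1$. Assume that $I$ is defined on pictures with fewer than $m$ circles, that it is invariant under moves and handle crossings between such pictures, and that it is equivariant under $\M_p(F)$. In particular:
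\begin{itemize}
\item[$(*)$] if a curve $c$ is disjoint from a picture $\Pi$ with fewer than $m$ circles, then $t_c$ fixes $I(\Pi)$.
\end{itemize}

A pair of pants $Q\subset F^\circ$ \textsl{straddles} $\Pi$ if it meets $\Pi$ in a single segment of an arc $a$, and this segment separates two boundary curves $z_1,z_2$ of $Q$. We call these the \textsl{feet}, and write $c$ for the third boundary curve.

\begin{lemma}\label{lem:straddle}
If $Q$ straddles a picture $\Pi$ with fewer than $m$ circles, then $t_c$ fixes $I(\Pi)$.
\end{lemma}

\begin{proof}
Let $R_i$ be the region containing $z_i$; possibly $R_1=R_2$. We start with three cases, in which the indices may be exchanged.

\smallskip\noindent(A) \textit{There is a tether disjoint from $Q$.}
Surger along it, and then push $z_2$ across $a$. The number of circles stays below $m$, and $c$ becomes disjoint from the picture. Apply $(*)$.

\smallskip\noindent(B) \textit{The region $R_1$ has degree at least two.}
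Push $z_2$ across $a$, obtaining a picture $\Pi'$ with a new circle $z$. Then $\Pi=\Pi'_\delta$ and $t_c^{\pm1}(\Pi)=\Pi'_{\delta'}$ for disjoint tethers $\delta,\delta'$ from $z$ to $a$. There is a tether $\delta''$ from $z$ to another arc, disjoint from both. If the region containing $\delta$ has degree at least two, this is because each component of the complement of $\delta\cup\delta'$ in it meets $z$. Otherwise $R_1=R_2$ and a polygon lies beyond $z_2$, so we use the other side of $z$. The pictures
\[\Pi'_\delta,\quad\Pi'_{\delta\delta''},\quad\Pi'_{\delta''},\quad\Pi'_{\delta'\delta''},\quad\Pi'_{\delta'}\]
have fewer than $m$ circles, and consecutive ones differ by a move.

\smallskip\noindent(C) \textit{The curve $z_1$ is non-separating in its component of $R_1\setminus z_2$.}
Then $z_1$ lies in a handle in that component. Crossing this handle over $a$ puts $z_1$ and $z_2$ on the same side of $a$, and makes the picture disjoint from $c$. Apply $(*)$.

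\smallskip
By (B) we may assume that $R_1$ and $R_2$ have degree one. Cut them along curves disjoint from $Q$ so that they become planar and stay connected. A \textsl{hole} is a side of one of these curves or a side of a circle. Each foot now encloses a set of holes. Using the standard generators of the pure braid group, write $t_c$ as a product of twists about curves disjoint from $\Pi$ and twists about the third boundary curves of straddling pants whose feet are parallel to holes. It therefore suffices to treat the case in which $z_1$ and $z_2$ are parallel to holes.

Suppose that neither (A) nor (C) applies. Then every side of a circle in a thick region is one of the feet. Hence all thick regions are joined to $R_1$ by paths crossing only arcs. If one of them has degree at least two, Lemma \ref{lem:bring} leads to (B) by moves disjoint from $Q$. So assume that they all have degree one. Then $\Pi$ has a circle, for otherwise the map would lift to an unbranched $d$-fold cover of $S$. Thus one foot is a side of a circle. Since (C) does not apply, so is the other.

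If a thick region has positive genus, use handle crossings away from $Q$ to bring a handle into $R_1$ or $R_2$, say $R_1$. Let $u$ be a non-separating curve in this handle. Apply the lantern relation to a four-holed sphere containing $Q$ with holes $z_1$, $z_2$ and $u$. It expresses $t_c$ through twists about curves disjoint from the picture, the curve enclosing $u$ and $z_2$, and the curve enclosing all three holes. Case (C) applies to the last two.

There remain the \textsl{bad} pictures: all thick regions are planar of degree one, and together they contain exactly two sides of circles. These are the feet. By \eqref{eq:count} and $n\neq2$, some region that is not thick is not an annulus. Starting from $z_1$ and moving away from $Q$, we cross some number $l\geq0$ of annular regions before reaching such a region. Tether the circle at $z_1$, and then push $z_2$ across $a$. The number of circles stays below $m$, and the new picture is straddled by a pair of pants with the same curve $c$. If $l=0$, the new picture is not bad, and the previous cases apply. Otherwise it is bad and $l$ has decreased.
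\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:level0}]
For a picture $\Pi$ with $m$ circles, set $I(\Pi)=I(\Pi_\delta)$, where $\delta$ is a tether. We check that this does not depend on $\delta$.

Any two tethers $\delta,\delta'$ are joined by a sequence of successively disjoint ones. Indeed, consider the intersection point nearest to the circle along $\delta$. If the tethers start on the same side of the same circle, follow $\delta$ to this point and continue along $\delta'$. Otherwise reroute $\delta'$ along $\delta$ and around its circle. The new tether can be made disjoint from $\delta'$, and it meets $\delta$ fewer times.

So let $\delta$ and $\delta'$ be disjoint. If they start on different circles or end on different arcs, then $\Pi_\delta$ and $\Pi_{\delta'}$ are one move away from $\Pi_{\delta\delta'}$, which has fewer than $m$ circles. If they join the same circle and arc from opposite sides, then $\Pi_\delta$ and $\Pi_{\delta'}$ differ by a handle crossing. If they do so from the same side, consider a neighborhood of the circle, the two tethers and the segment of the arc between them. Pushed off the arc, it is a pair of pants that straddles $\Pi_\delta$, and $\Pi_{\delta'}=t_c^{\pm1}(\Pi_\delta)$. Lemma \ref{lem:straddle} applies.

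It remains to check invariance under a non-increasing move or a handle crossing $\mu$ applied to $\Pi$. For a tether this is the definition. Otherwise there is a tether $\delta$ disjoint from $\mu$. This is clear unless $\mu$ is a bridge that separates a thick region. In that case it joins two different sides of one polygon, and each of the two parts has sides of all types. Now $I(\Pi)=I(\Pi_\delta)=I(\Pi_{\delta\mu})=I(\Pi_\mu)$ by induction. If $\mu$ deletes the circle of $\delta$, then $\Pi_\mu$ is simply isotopic to $\Pi_\delta$. Equivariance is clear.
\end{proof}

\section{Cancelling negative sheets}\label{sec:negative}

Fix a standard map $f$ of level $k\geq1$. A \textsl{cancelling arc} is a simple arc $e\subset F^\circ$ from a negative vertex to a positive one whose image is homotopic in $S^\circ$, relative to its endpoints, into $\partial D$. A neighborhood of $e$ and its two vertices is a disk whose boundary is null-homotopic in $S^\circ$. Replacing $f$ on this disk by a null-homotopy gives a well-defined state $f_e$ of level $k-1$. Every fold is a cancelling arc. Conversely, every cancelling arc is a fold in some picture of the state.

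Two cancelling arcs are \textsl{adjacent} if they are disjoint and do not join the same pair of vertices. They are \textsl{equivalent} if they are related by adjacencies and isotopies.

\begin{lemma}\label{lem:adjacent}
If $e$ and $e'$ are adjacent, then $f_e$ and $f_{e'}$ are equal, or they can be cancelled to the same state of level $k-2$.
\end{lemma}

\begin{proof}
If the arcs have no common vertex, cancel both. Otherwise a neighborhood of the two arcs and the three vertices is a disk, which we may assume to be mapped into a disk slightly larger than $D$. Both cancellations leave a single vertex in it. Any two such maps with the same boundary values are homotopic through standard maps, after moving and rotating that vertex.
\end{proof}

\begin{lemma}\label{lem:annulus}
Let $e,e'$ be disjoint cancelling arcs with the same vertices, and let $A$ be a regular neighborhood of the arcs and the vertices. If the boundary curves of the annulus $A$ are null-homotopic in $S^\circ$, then $e$ and $e'$ are equivalent.
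\end{lemma}

\begin{proof}
Cap off $F\setminus\Int A$ by disks mapped into $S^\circ$. Some component $F'$ of the result has positive degree. Lift $F'^\circ\to S^\circ$ to the covering corresponding to the image of $\pi_1(F'^\circ)$. The lift has positive degree. So the covering is finite, and each of its boundary curves is the image of the boundary of a positive vertex. It follows that every path in $S^\circ$ from the image of a point of $F'^\circ$ to $\partial D$ is homotopic to the image of a path from that point to a positive vertex, if the endpoint is allowed to slide along $\partial D$.

Join the negative vertex of $e$ to a cap of $F'$ by an arc in $A$ disjoint from $e\cup e'$. Continue it in $F'$ to a positive vertex, so that its image is homotopic into $\partial D$. Remove the double points by pushing them back along the path and across the cap. The result is a cancelling arc adjacent to both $e$ and $e'$.
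\end{proof}

\begin{lemma}\label{lem:folds}
All folds of a picture are equivalent.
\end{lemma}

\begin{proof}
The folds are disjoint, so this is clear unless they all join the same two vertices. Suppose they do. Consider the two ends of arcs next to a fold, on the same side of it, one at each vertex. They lie over the same endpoint of some $\alpha_i$. If they do not belong to a fold, they belong to a positive and a negative arc, and we surger these along a bridge parallel to the given fold. This keeps all the old folds and creates two new ones.

Repeating, we either create a fold with a different pair of vertices, or we reach a picture in which all $2r$ arcs at the two vertices are folds between them. In the latter case, one boundary curve of the annulus around two consecutive folds lies in a region, so it is null-homotopic in $S^\circ$. The other is its band sum with the boundary of a neighborhood of one fold and the two vertices, so it is null-homotopic too. Apply Lemma \ref{lem:annulus}.
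\end{proof}

Thus a picture $\Pi$ with folds determines an equivalence class $[\Pi]$ of cancelling arcs. In a picture without folds, a region or a bridge is \textsl{mixed} if it meets both positive and negative arcs. Surgery along a mixed bridge $\delta$ creates two folds, and we put $[\delta]=[\Pi_\delta]$.

A move affects at most two arcs, and a picture with folds has at least one over each endpoint of some $\alpha_i$. If a move affects all the folds, it therefore joins two such folds, and it is the inverse of a mixed surgery. Hence two pictures with folds that differ by a move have a fold in common, and have the same class.

\begin{lemma}\label{lem:mixed}
If $n+2k\chi(S)\neq2$, all mixed bridges of a picture without folds have the same class.
\end{lemma}

\begin{proof}
Disjoint mixed bridges with different labels have the same class, because performing both surgeries gives a picture with folds.

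A \textsl{track} is an isotopy class of arcs in a region from a positive polygon $\beta_+$ to a negative polygon $\beta_-$, with the ends free to slide. Any two tracks are joined by a sequence of successively disjoint ones: follow the first from its positive end to the first intersection, continue along the second, and repeat. Disjoint tracks carry disjoint bridges with different labels. So it suffices to show that every track is \textsl{flexible}, meaning that all bridges on it have the same class.

Number the sides of the universal covers of $\beta_\pm$ by integers, compatibly with their types. The bridges on a track are then $\delta(s,t)$ with $s\equiv t\pmod{2r}$. Since the polygons have opposite signs, $\delta(s,t)$ and $\delta(s+1,t+1)$ are parallel. They produce isotopic folds at the corners between them. So the class depends only on $s-t$. The track is flexible in the following cases, and in those obtained by reversing the signs.
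\begin{enumerate}[(a)]
\item The polygon $\beta_+$ has degree at least two. Then $\delta(s,t)$ is disjoint from $\delta(s+j+2r,t+j)$ for $0<j<2r$, and we can choose $j$ so that the labels differ.
\item The region has another positive polygon, or there is another mixed region. Then some mixed bridge with a different label is disjoint from both $\delta(s,t)$ and $\delta(s+2r,t)$.
\end{enumerate}

Suppose that $\delta$ lies on an inflexible track. Then $\beta_\pm$ have degree one. The Dehn twists about curves parallel to $\beta_\pm$ act on equivalence classes of cancelling arcs, and each of them changes $s-t$ by $\pm2r$. So neither fixes $[\delta]$. Perform any move that is disjoint from $\delta$ and creates no folds. It preserves $[\delta]$. It also leaves untouched either all positive or all negative arcs, and hence one of the two curves. So the track of $\delta$ stays inflexible. We will reach (a) or (b) by such moves, which is a contradiction. Note that $\delta$ does not separate its region.

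First remove all circles by tethers. If some region has positive or negative degree at least two, Lemma \ref{lem:bring} leads to (a) or (b). Otherwise, by \eqref{eq:count} and the hypothesis, some region has positive genus. Bring a handle into the region of $\delta$ by handle crossings.

The positive polygons and arcs are now the vertices and edges of a connected $(d+k)$-fold covering of the bouquet of circles dual to the $\alpha_i$. The negative ones form a connected $k$-fold covering. Since $d+k>k$, some word $w$ lifts to a closed path at $\beta_-$ but not at $\beta_+$. Push one foot of the handle along $w$ across negative arcs. It returns to the region of $\delta$, leaving on the tube a sequence of circles that spells $w$. Remove these circles, starting with the last, by tethers to positive arcs. This drags the foot along $w^{-1}$ from $\beta_+$ to a different positive polygon. The tube now joins that polygon to the region of $\delta$, so (b) holds.
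\end{proof}

\begin{proposition}\label{prop:cancel}
A state of level $k\geq1$ has a cancelling arc. If $n+2k\chi(S)\neq2$, all its cancelling arcs are equivalent.
\end{proposition}

\begin{proof}
Call a picture \textsl{visible} if it has a fold or a mixed region. An invisible picture has circles, and it has tethers to arcs of each sign, because $F$ is connected. Removing circles therefore leads to a visible picture, which proves the first assertion.

Lemmas \ref{lem:folds} and \ref{lem:mixed} define $[\Pi]$ for visible pictures. It suffices to extend this class to all pictures so that it is invariant under moves, since every cancelling arc is a fold in some picture. We have already treated moves in which one of the two pictures has folds. So let $\mu$ be a non-increasing move that creates no folds, applied to a visible picture without folds. There is a mixed bridge $\delta$ disjoint from $\mu$. Indeed, if $\mu$ separates a mixed region, it joins two different sides of one polygon. Then both parts have sides of all types of that sign, and one part contains a polygon of the other sign. Hence $\Pi_\mu$ is visible and $[\Pi]=[\Pi_\delta]=[\Pi_{\delta\mu}]=[\Pi_\mu]$.

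Now use induction on the number $m$ of circles. For an invisible picture set $[\Pi]=[\Pi_\tau]$, where $\tau$ is a tether. Tethers $\tau,\tau'$ to arcs of opposite signs lie in different regions, and $\Pi_{\tau\tau'}$ has fewer than $m$ circles. So $[\Pi_\tau]=[\Pi_{\tau'}]$, and the choice of tether does not matter. Given a non-increasing move $\mu$, choose the sign of $\tau$ so that $\mu$ does not take place in a region with polygons of that sign. Then $[\Pi]=[\Pi_\tau]=[\Pi_{\tau\mu}]=[\Pi_\mu]$, by induction and the definition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
The hypothesis says that $n+2k\chi(S)\neq2$ for all $k\geq0$. Proposition \ref{prop:level0} defines $I$ on states of level zero. For higher levels, define inductively $I(f)=I(f_e)$, where $e$ is a cancelling arc. By Lemma \ref{lem:adjacent} and Proposition \ref{prop:cancel}, this does not depend on $e$.

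Let $q$ be a simple cover homotopic to $p$. Choose $D$ and the $\alpha_i$ away from both branch sets. For a generic homotopy, the preimage of the center of $D$ is a $1$-manifold in $F\times[0,1]$ on which time is a Morse function. So the states of $p$ and $q$ are related by cancellations and their inverses, and $I(p)=I(q)$. By Proposition \ref{prop:coarse}, these are the isotopy classes of $p$ and $q$.
\end{proof}

\begin{remark}\label{rmk:exist}
The existence of cancelling arcs, tethers and absorptions needs no hypothesis on $n$. So the same steps deform any $\pi_1$-surjective map of degree $d\geq3$ that is compatible with the orientation systems to a simple branched cover, as in \cite{Ed}.
\end{remark}

\section{Mapping classes that do not lift}\label{sec:exceptional}

By Theorem \ref{thm:GK}, it suffices to prove Theorem \ref{thm:2} for one cover with each given $d$ and $n$. Fix a metric of constant curvature on $S$, and let $\T$ be the Teichm\"uller space of $F$. When the surfaces are non-orientable, we use complex analysis on their orientation covers. The space $\T$ is contractible, and $\langle t_c\rangle$ acts freely on it for any essential two-sided curve $c$ that does not bound a M\"obius band.

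If $t_c^m\in\im\lambda_p$, we can pull back the conformal structure of $S$ along the corresponding isotopy of covers. This gives a loop in $\T/\langle t_c\rangle$ that represents $t_c^m$ and along which $p$ is homotopic to a weakly conformal map. We call it the \textsl{Hurwitz loop}. We show that it cannot exist when $m\neq0$.

\subsection{The examples}
Write $n=2-2k\chi(S)$.

If $k\geq1$, choose connected unbranched covers $X_+$ and $X_-$ of $S$, of degrees $d+k$ and $k$, whose fundamental groups together generate $\pi_1(S)$. For $\chi(S)<0$, take cyclic covers defined by the two coordinates of an epimorphism $\pi_1(S)\to\Z^2$. For the torus, take $k=1$. For the Klein bottle, take $k=2$, with $X_-$ the orientation cover and $X_+$ a Klein bottle.

Let $C=X_+\times_SX_-$ and fix a small radius $\rho$. Given $x=(x_+,x_-)\in C$, delete the $\rho$-disks centered at $x_\pm$, and identify the two boundary circles through their projections to $S$. The resulting surfaces $F_x$ form a bundle over $C$. Let $F$ be one of them and $c$ the gluing circle. The projections define a $\pi_1$-surjective map $F\to S$ of degree $d$, folded along $c$. By Remark \ref{rmk:exist} it is homotopic to a simple cover $p$, which has $n$ branch points.

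If $\chi(S)<0$ and $k=0$, take a connected cyclic unbranched $d$-fold cover $Y\to S$. Let $C\subset Y\times Y$ be the set of pairs of distinct points with the same image. Choose $(y_1,y_2)\in C$ related by a generator of the deck group, and join these points by a tube mapped with two branch points. This is a primitive simple cover $p\colon F\to S$. Let $z$ be the waist of the tube, and let $c$ bound a disk in $Y$ containing both feet.

In all cases $c$ is separating and $p(c)$ is null-homotopic, so $t_c\in\M_p(F)$.

\subsection{Case 1: $\chi(S)=0$}
If $S$ is a torus, write $F=T_0\#T_1$, with $T_0=X_+$. If $S$ is a Klein bottle, the orientation cover of $F$ is $T_1\#T_0\#T_2$, and its deck involution $\sigma$ exchanges $T_1$ and $T_2$. In both cases the tori $T_i$ with $i\geq1$ map with negative degree. Choose symplectic bases $A_i,B_i$ of $H_1(T_i)$. In the second case, arrange that $\sigma A_0=A_0$, $\sigma A_1=A_2$ and $\sigma B_1=-B_2$.

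Let $(\tau_{ij})$ be the period matrix, which is a function on $\T/\langle t_c\rangle$. In the second case the symmetry gives $\tau_{02}=-\overline{\tau_{01}}$. A Jacobian is not a product of principally polarized varieties, so $\tau_{01}$ never vanishes. In a plumbing coordinate $t$ for $c$, we have $\tau_{01}=\kappa t+O(|t|^2)$ with $\kappa\neq0$ \cite[Chapter III]{Fa}. Hence $\tau_{01}$ has winding number $\pm m$ along every loop representing $t_c^m$.

Along the Hurwitz loop, the pull-back of the translation form of the base torus is holomorphic, with constant periods $a_i$ and $b_i=\sum_j\tau_{ij}a_j$. Since the degrees of the $T_i$ with $i\geq1$ are negative and $\Imag\tau$ is positive definite,
\[0>\sum_{i\geq1}\Imag(\overline{a_i}\,b_i)\geq\Imag\Big(a_0\sum_{i\geq1}\overline{a_i}\,\tau_{0i}\Big).\]
The right-hand side is a fixed real linear function of $\tau_{01}$. So $\tau_{01}$ stays in an open half-plane, and $m=0$.

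\subsection{Case 2: $\chi(S)<0$}
Scale the metric on $S$ to have area one, and put $E_0=d+2k$. For each $X\in\T$ there is a unique harmonic map $h_X$ homotopic to $p$, and it depends smoothly on $X$ \cite{ES,Ha,EL}. Let $E(X)$ be its energy, normalized so that energy is at least area, with equality for weakly conformal maps. Thus $E\geq d$, and $E=d$ along the Hurwitz loop. The differential $dE$ is a constant multiple of the Hopf differential $\Phi$ of $h_X$ \cite{We}. Its norm in the Teichm\"uller metric is therefore a constant multiple of $\|\Phi\|_{L^1}$. We write $\ell$ for hyperbolic length on $X$.

We recall the standard compactness properties \cite{SU,SY}. Let $X_j$ have bounded energy. By the collar lemma, sufficiently short curves are null-homotopic in $S$. After passing to a subsequence and changing markings, the $X_j$ converge to a stable surface, possibly with nodes. The harmonic maps converge smoothly away from the nodes, with no bubbles because $S$ has negative curvature. The limit extends to a harmonic map $h$ on the normalization, and its energy is at most $\liminf E(X_j)$.

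\begin{lemma}\label{lem:PS}
If $E(X_j)$ converges and $\|dE(X_j)\|\to0$, then $\lim E(X_j)\leq E_0$. If moreover the systoles of the $X_j$ are bounded below, then $\lim E(X_j)=d$.
\end{lemma}

\begin{proof}
The limit $h$ is weakly conformal. So on each component it is constant or a branched cover, of some signed degree $d_i$, and $\sum d_i=d$.

No energy is lost in the necks. On a neck $[0,L]\times S^1$, put $\Theta(t)=\int|\partial_\theta h_{X_j}|^2d\theta$. The Bochner formula gives $\Theta''\geq2\int|\nabla_\theta\partial_\theta h_{X_j}|^2d\theta$. The circles lift to closed curves in the hyperbolic plane, so Wirtinger's inequality gives $\Theta''\geq\mathrm{const}\cdot\Theta$, with a positive constant. Hence $\int\Theta\,dt\leq\mathrm{const}\cdot(\Theta(0)+\Theta(L))$, which is small when the ends of the neck are far out in the cusps. The radial and angular energies differ by at most a multiple of $\|\Phi\|_{L^1}$. Therefore $\lim E(X_j)=\sum|d_i|$.

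If only one component is non-constant, this sum is $d$. Otherwise at least two non-constant components each carry a node. The Riemann--Hurwitz formula then gives
\[\sum|d_i|\,|\chi(S)|\leq|\chi(F)|-2=(d+2k)\,|\chi(S)|.\qedhere\]
\end{proof}

For $\eta,\varepsilon>0$ define the $t_c$-invariant set
\[N=\begin{cases}\{\ell(c)<\eta,\ E<E_0\}&\text{if }k\geq1,\\
\{\eta/2<\ell(z)<\eta,\ E<E_0+\varepsilon\}&\text{if }k=0.\end{cases}\]
In the next two lemmas, $\eta$ is sufficiently small, and $\varepsilon$ is sufficiently small in terms of $\eta$.

\begin{lemma}\label{lem:loop}
If $t_c^m\in\im\lambda_p$, then $N/\langle t_c\rangle$ contains a loop representing $t_c^m$.
\end{lemma}

\begin{proof}
There is a \textsl{model loop} representing $t_c^m$ along which $E<E_0+\varepsilon/2$ and along which $c$, or $z$ if $k=0$, is as short as we like. For $k\geq1$, join $X_+$ and $X_-$ by a very long cylinder and twist it. For $k=0$, attach a very long tube to $Y$ and rotate its feet around each other. The energy bound follows by testing with a map that is made constant near the feet by a logarithmic cut-off, and that runs along a fixed path on the tube.

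The Hurwitz loop and the model loop bound a singular annulus in $\T/\langle t_c\rangle$. The Teichm\"uller metric is complete, and by Lemma \ref{lem:PS} the norm $\|dE\|$ is bounded below on each set $\{E_0+\varepsilon/2\leq E\leq\mathrm{const}\}$. So a pseudo-gradient flow pushes the annulus into $\{E<E_0+\varepsilon\}$, keeping its boundary fixed.

If $k=0$, cover this sublevel set by its open subsets $O_1=\{\ell(z)<\eta\}$ and $O_2=\{\ell(z)>\eta/2\}$. The model loop lies in $O_1$, the Hurwitz loop lies in $O_2$, and $O_1\cap O_2=N$.

If $k\geq1$, flow for one more unit of time, with speed at most one. A trajectory either enters $\{E<E_0\}$, or it passes a point where $E_0\leq E<E_0+\varepsilon$ and $\|dE\|=O(\varepsilon)$. By Lemma \ref{lem:PS}, such a point has a very short curve, because $E_0>d$. Lengths change by a bounded factor over Teichm\"uller distance one. So the annulus ends up in the union of the following open subsets of $\{E<E_0+\varepsilon\}$:
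\[O_1=\{\ell(c)<\eta\},\qquad O_2=\{E<E_0\}\cup\{\ell(c')<\eta\text{ for some curve }c'\neq c\}.\]
Again one boundary loop lies in $O_1$ and the other in $O_2$. Since $\pi_1(X_\pm)$ inject into $\pi_1(S)$, every essential curve $c'\neq c$ with null-homotopic image crosses $c$. So $c$ and $c'$ cannot both be short, and $O_1\cap O_2=N$.

In both cases choose a smooth function on the annulus that is $0$ on the first boundary loop and off $O_2$, and $1$ on the second boundary loop and off $O_1$. A regular level between these values contains a curve parallel to the boundary. This is the required loop.
\end{proof}

Let $e$ denote $c$ if $k\geq1$, and $z$ if $k=0$.

\begin{lemma}\label{lem:neck}
Let $X\in N$, and let $\Delta$ be the $\rho$-disk centered at the image of a point of the geodesic $e$. Then $h_X$ is a covering over $S\setminus\Int\Delta$. The preimage of $\Delta$ consists of disks and one annulus $K$ with core $e$, and each of their boundary circles maps homeomorphically onto $\partial\Delta$. If $k\geq1$, then $h_X(K)$ misses a point of $\Int\Delta$.
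\end{lemma}

\begin{proof}
Let $k\geq1$, and consider a sequence with $\ell(c)\to0$ and $E<E_0$. No other curve is pinched. The two components of the limit map with degrees $d+k$ and $-k$, and their total energy is at most $E_0$. So both maps are weakly conformal, and they are the unbranched covers $X_\pm\to S$.

Lift the neck to the hyperbolic plane. Its ends lie near lifts of the images of the two branches of the node. Suppose that these two points stay a definite distance apart, and choose small disjoint disks around them. The parts of $X_j$ outside the neck map diffeomorphically onto $X_\pm$ with these disks removed, by smooth convergence. The neck must cover both disks, by a winding number count. So the area is at least $E_0$, a contradiction. Thus the two points approach each other. By the maximum principle, the neck maps close to them. This gives the first two assertions. If $h_X(K)$ contained $\Int\Delta$, almost every point of $S$ would have at least $d+2k$ preimages, since $K$ has degree zero. This would again contradict $E<E_0$.

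Let $k=0$. First fix $\eta$, and consider a sequence with $\eta/2<\ell(z)<\eta$ and $E\to d$. A pinched curve would be disjoint from $z$ and null-homotopic in $S$, so it would bound a disk in $Y$ containing both feet. One component of the limit would have degree $d$, and the other would have a homotopically non-trivial map, because $p$ is primitive. This is impossible, as the total energy is at most $d$. So, up to markings, a subsequence converges smoothly to a conformal branched cover with total branching two and $\ell(z)\leq\eta$.

Such covers degenerate only when the two branch points collide along an interval that lifts to a vanishing cycle, and that cycle is then the only short curve. So for small $\eta$ the statement holds for these covers. It persists under small smooth perturbations, and hence holds on $N$ for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
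Only Case 2 remains. Suppose that $t_c^m\in\im\lambda_p$, and take the loop given by Lemma \ref{lem:loop}. Choose a point of the geodesic $e$ continuously along this loop, so that the disks $\Delta$ of Lemma \ref{lem:neck} vary continuously.

Let $k\geq1$. The covering over $S\setminus\Int\Delta$ identifies the two components of $F\setminus\Int K$ with $X_\pm$ minus two disks, centered at a point $x\in C$. If $y\in\Int\Delta$ is not in $h_X(K)$, then $K\to\Delta\setminus\{y\}$ is homotopic relative to the boundary to a map into $\partial\Delta$. This determines a product structure $K\cong\partial\Delta\times[0,1]$, up to isotopy relative to the boundary.

The product structure does not depend on $y$. Indeed, given another missed point $y'$, the class of $\partial\Delta$ generates its own centralizer in the free group $\pi_1(\Delta\setminus\{y,y'\})$. So $K$ can be deformed into $\partial\Delta$ in the complement of both points at once. We thus obtain an isotopy class of homeomorphisms $F\to F_x$ that varies continuously along the loop. Consequently, $t_c^{\pm m}$ is the monodromy of the bundle $\{F_x\}$ along a loop in $C$.

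Collapse the $X_-$ side to a point. Then $t_c^m$ becomes trivial, while the monodromy becomes the point push along the projection of the loop to $X_+$. By the Birman exact sequence, this projection is null-homotopic. Since $C\to X_+$ is a covering, the loop is null-homotopic in $C$. So $t_c^m$ is trivial, and $m=0$.

Let $k=0$. Now the covering identifies $F\setminus\Int K$, capped off by two marked disks, with $Y$ marked at a pair $(y_1,y_2)\in C$. So the twist $t_c^{\pm m}$ of the twice-marked surface is the braid traced by a loop in $C$. Forgetting $y_2$ makes the twist trivial. Hence the projection of the loop to the first factor is null-homotopic. Since $C\to Y$ is a covering, the loop is null-homotopic in $C$, and again $m=0$.

Finally, the covers $p\circ t_c^m$, for $m\in\Z$, are all homotopic and pairwise non-isotopic.
\end{proof}

\end{document}
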